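\documentclass{amsart}
\usepackage{amsmath,amssymb}

\renewcommand{\H}{\mathrm{H}}
\renewcommand{\S}{\mathbf{S}}
\newcommand{\s}{\mathcal}
\newcommand{\f}{\mathfrak}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Fbar}[1]{\bar{\F}_{#1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{A reciprocity law for weight $1$ torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
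Weight $1$ modular forms over $\Fbar{p}$ that do not lift to characteristic zero are counted by torsion in coherent cohomology. The orders of these torsion groups are large integers with no visible pattern. We prove that at prime level $\nu\equiv1\bmod 12$, with a fixed $\eta$-multiplier, the order obeys an explicit congruence modulo $\nu$. Its main term is Merel's number $\prod_{i<\nu/2}i^i$ from the theory of the Eisenstein ideal.

The congruence forces nonliftable eigenforms to exist. For any finite set of primes $\Sigma$ and a positive proportion of primes $\nu$, there is a weight $1$ eigenform of level $16\nu$ and quadratic character of conductor $4$, in a characteristic $p\notin\Sigma$, whose projective Galois image contains $\PSL_2(\F_p)$.
\end{abstract}

\maketitle

\section*{Introduction and Motivation}

Let $f$ be a cuspidal Katz eigenform of weight $1$ and level $N$ over $\Fbar{p}$, with $p\nmid 2N$. Its Galois representation $\rho_f$ is unramified outside $N$, even at $p$ \cite{Edi92,CV}. Write $K_f$ for the number field cut out by the projectivization of $\rho_f$. When $f$ does not come from characteristic zero, $\Gal(K_f/\Q)$ can be a large group $\PSL_2(\F_q)$ or $\PGL_2(\F_q)$.

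Nonliftable forms are detected by the torsion in $\H^1(X_1(N),\underline{\omega}(-\mathrm{cusps}))$. Schaeffer's Hecke stability method \cite{Sch} finds them in all characteristics at once. The work that we build on falls into three parts.

\begin{itemize}
\item[I.] {\bf The torsion appears to be large and irregular.}

Schaeffer tabulates it for a fixed character and levels $3\nu$ with $\nu$ prime. Prime factors with more than twenty digits appear before $\nu=600$. He conjectures that the torsion for $X_1(N)$ grows at least exponentially in the index of $\Gamma_1(N)$.

\item[II.] {\bf Forms with large image have been found in particular characteristics.}

There are computed examples of Mestre \cite{Edi06}, Buzzard \cite{Buz} and Schaeffer. Arias-de-Reyna, Legrand and Wiese \cite{ALW} construct infinite families for $p\in\{3,5,7,11\}$.

\item[III.] {\bf Nonliftable forms exist in every characteristic.}

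This is a theorem of Calegari \cite{Cal}. His construction deforms dihedral representations, so it does not produce eigenforms with large image.
\end{itemize}

Our purpose is to show that the integers in (I.) are less irregular than they look. In families of the same kind, with $\nu$ varying and everything else fixed, we determine the order of the torsion {\it modulo $\nu$}, up to roots of unity of bounded order. This order is a product over the characteristics in which nonliftable forms exist, so the congruence is a reciprocity law tying those characteristics to the level.

The law can be used as in Euclid's proof that there are infinitely many primes. Choose $\nu$ so that every prime on a given list is a fourth power modulo $\nu$ while the order of the torsion is not. Then some new prime divides the torsion.

We do not prove Schaeffer's growth conjecture. The lower bound that we obtain (Theorem \ref{ThmGrowth}) is only polynomial.

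\subsection*{Outline}

Section \ref{S1} defines the torsion orders and states the results. Section \ref{S2} proves the reciprocity law, by restricting Mumford's isomorphism on the moduli of stable curves to the bad fiber of $X_0(\nu)$. Section \ref{S3} shows by a sieve argument that Merel's number is often not a fourth power. Section \ref{S4} contains the applications and an example.

\section{Weight $1$ torsion and main results}\label{S1}

Throughout, $\nu\ge37$ is a prime with $\nu\equiv1\bmod12$, and $s=(\nu-1)/12$.

\subsection{Torsion as a determinant}\label{S1-det}

For $k\in\{2,4,6,8\}$ let $d_k$ be the dimension of $\S_k(\Gamma_0(\nu))$. Then $d_2=s-1$, and $d_k=(k-1)s$ for the other three weights. Let $\S_k(\Gamma_0(\nu);\Z)$ be the lattice of forms with integral $q$-expansion, and let $t_k$ be the order of the cokernel of
\begin{equation}\label{coeffs}
\S_k(\Gamma_0(\nu);\Z)\to\Z^{d_k}:F\mapsto(a_1(F),\ldots,a_{d_k}(F)).
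\end{equation}
Equivalently, $t_k$ is the index of the span of $T_1,\ldots,T_{d_k}$ in the Hecke algebra. We will see that it is finite and prime to $\nu$. For $k=2$ this goes back to the theorem of Atkin and Ogg \cite{Ogg} that $\infty$ is not a Weierstrass point of $X_0(\nu)$. See \cite{AMR,Dicks} for higher weights.

These integers are orders of weight $1$ torsion. Let $m$ be prime to $6\nu$, and let $F$ be a cusp form of weight $k$ over $\Z/m\Z$. The first $d_k$ coefficients of $F$ vanish exactly when
\[F(z)/\eta(\nu z)^{2k-2},\]
which has weight $1$, vanishes at both cusps. (For $k=2$ the residue theorem for $F(z)\eta(z)^2\eta(\nu z)^{-2}dq/q$ supplies one further vanishing coefficient.) So, away from $2$ and $3$, $t_k$ counts the weight $1$ cusp forms for $\Gamma_0(\nu)$ with the multiplier of $\eta^{2-2k}$ and with torsion coefficients. There are no nonzero forms of this type in characteristic zero.

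\subsection{The reciprocity law}

Write $\nu=a^2+3b^2$ with $a,b>0$, and let
\[\s{M}=\prod_{i=1}^{(\nu-1)/2}i^{\,i}\in\F_\nu^\times\]
be {\it Merel's number} \cite{Merel}. For $x,y\in\Fbar{\nu}^\times$ we write $x\doteq y$ when $x^{12}=y^{12}$.

\begin{theorem}\label{ThmLaw}
The integers $t_k$ are prime to $\nu$, we have $t_6=t_8$, and modulo $\nu$
\[t_2^{36}\doteq24^{18}(2a)^{4}\s{M}^4,\qquad
t_4^{36}\doteq2^{-18}(2a)^{-8}\s{M}^4,\qquad
t_6^{36}\doteq6^{-18}(2a)^{4}\s{M}^4.\]
\end{theorem}

\begin{remark}
Two earlier ideas are close to the proof. Chinburg, Pappas and Taylor \cite{CPT} use Riemann--Roch on integral models of modular curves to compute ideal classes attached to lattices of cusp forms. Here the class group is trivial, and we follow a generator into the bad fiber instead. The link between $\s{M}$ and the discriminant of the Hasse polynomial is due to Lecouturier \cite{Lec}.
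\end{remark}

\subsection{Forcing nonliftable forms}

Let $\varepsilon$ be the quadratic character of conductor $4$.

\begin{theorem}\label{ThmFields}
Let $\Sigma$ be a finite set of primes. For a set of primes $\nu$ of positive lower density there exist a prime $p\notin\Sigma$ dividing $t_4$ and an eigenform $f\in\S_1(16\nu,\varepsilon;\Fbar{p})$ such that
\begin{itemize}
\item[a.] $\Gal(K_f/\Q)$ is $\PSL_2(\F_q)$ or $\PGL_2(\F_q)$ for a power $q$ of $p$; and
\item[b.] $K_f$ is unramified outside $2\nu$, and its inertia groups at $\nu$ have order $p$.
\end{itemize}
\end{theorem}

For $p\ge7$ such an $f$ lifts to characteristic zero in weight $1$ at no level. The character and the level away from $\nu$ do not depend on $\Sigma$. So unboundedly large primes occur within a single family of the kind tabulated in \cite{Sch}.

\begin{theorem}\label{ThmGrowth}
Let $0<\epsilon<\frac12$. Then $t_2t_4>\nu^{1/2-\epsilon}$ for all but $\mathrm{O}(X^{1-\epsilon}\log^2X)$ of the primes $\nu\le X$ with $\nu\equiv1\bmod12$.
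\end{theorem}

\section{Proof of the reciprocity law}\label{S2}

We will express each of $t_4,t_6,t_8$ modulo $\nu$ as a power of $t_2$ times an explicit quantity. The three powers are different. Serre duality gives $t_6=t_8$, and this equation can then be solved for $t_2^{36}$.

\subsection{The arithmetic surface}

Let $Y$ be the coarse modular curve $X_0(\nu)$ over $\Z$, with dualizing sheaf $\Omega$ and Fricke involution $w$. We use the following facts from \cite[VI.6, VII]{DR} and \cite[II.1]{Mazur}.
\begin{itemize}
\item $Y$ is a regular scheme and a stable curve of genus $s-1$. It is smooth over $\Z[\frac1\nu]$ with geometrically irreducible fibers.
\item The cusps are disjoint sections $c_\infty,c_0$ exchanged by $w$, and $q$ is a formal parameter along $c_\infty$.
\item The fiber at $\nu$ is the union of two lines $C_\infty$ and $C_0$, which meet $c_\infty$ and $c_0$ respectively. They have coordinates $x=j$ and $y=w^*j$, and they cross at $s$ nodes.
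\end{itemize}
In either coordinate the nodes are the roots of the monic supersingular polynomial $J\in\F_\nu[X]$. Put $J_2=J(1728)$ and $J_3=J(0)$. These are nonzero because $\nu\equiv1\bmod12$. Let $V$ be the product of the differences of the roots of $J$, so that $V^2=\disc J$.

For $e=2,3$ the generic fiber has two elliptic points of order $e$. Let $D_e$ be their closure in $Y$.

\begin{lemma}\label{LemElliptic}
The divisors $D_2,D_3,c_\infty,c_0$ are pairwise disjoint and lie in the smooth locus. The divisor $D_2$ meets the fiber at $\nu$ in the points $x=1728$ and $y=1728$, and $D_3$ meets it in $x=0$ and $y=0$. The schemes $D_2$ and $D_3$ are spectra of quadratic orders, of discriminants $\f{d}_2=-16$ and $\f{d}_3=-27$.
\end{lemma}

\begin{proof}
Elliptic points have integral $j$-invariant, so they avoid the cusps. The curves with $j=0,1728$ are ordinary at $\nu$. Of the two subgroups of order $\nu$ stable under the extra automorphisms, one reduces to the kernel of Frobenius and the other is \'etale. This gives the claims at $\nu$, and shows that $D_e$ is \'etale there.

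Let $(E,C)$ be a geometric point in characteristic $p\ne\nu$. The group $\Aut(E,C)$ has order prime to $\nu$ and embeds in a Borel subgroup of $\SL_2(\F_\nu)$. So it is cyclic, of order $2$, $4$ or $6$. On $D_e$ its order is $2e$, and therefore $D_2\cap D_3$ is empty.

The completed strict local ring of $Y$ at $(E,C)$ is the ring of invariants of $G=\Aut(E,C)$ in the universal deformation ring of $E$ \cite[8.2.3]{KM}. In it, $D_e$ is the closure of the image of the characteristic zero points fixed by $G$. This depends only on $(E,G)$. Given $(E,G)$ with $G$ cyclic of order $2e$, there are two choices of $C$, namely the eigenlines of $G$. They give the same point of $Y$ exactly when some automorphism of $E$ acts on $G$ by inversion.

It follows that $D_e$ is \'etale at $p\ge5$, where $\Aut(E)$ is abelian. It also follows that the discriminant at $p=2,3$ is the same for all primes $\nu\equiv1\bmod12$, including $\nu=13$. Over $\Z[\frac1{13}]$ the curve $X_0(13)$ is a line with coordinate $h=13\eta(13z)^2/\eta(z)^2$. By Klein's formulas for $j$ and $j-1728$ in terms of $h$, the divisors $D_2$ and $D_3$ are cut out by $h^2+6h+13$ and $h^2+5h+13$.
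\end{proof}

Because $\nu\equiv1\bmod12$, the quotient $v=\eta(z)^2/\eta(\nu z)^2$ is a rational function on $Y$, and $v\cdot w^*v=\nu$. Define a rational section of $\Omega^6$ by
\[\alpha=v^{-6}\Delta(z)\Bigl(\frac{dq}{q}\Bigr)^6=\frac{(dj)^6}{v^6j^4(j-1728)^3}.\]
It is invariant under $w$.

\begin{lemma}\label{LemUnits}
We have
\[\dv v=s(c_0-c_\infty)+C_0,\qquad\dv\alpha=(6s-5)(c_\infty+c_0)-3D_2-4D_3.\]
The function $v$ restricts to $J(x)$ on $C_\infty$, and $w^*v$ restricts to $J(y)$ on $C_0$. At each node, $v$ and $w^*v$ are local coordinates with product $\nu$.
\end{lemma}

\begin{proof}
The horizontal parts are read off from the formulas. The $q$-expansions of $v$ and $\alpha$ are integral with leading coefficient $1$, so $C_0$ is the only vertical component that can occur. Its multiplicity follows from $w^*v=\nu/v$ and $w^*\alpha=\alpha$. On $C_\infty$ the function $v$ is a monic polynomial in $x$ of degree $s$. It vanishes at the $s$ nodes, so it is $J(x)$. The other claims follow.
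\end{proof}

\subsection{Line bundles without sections}

For $n\ge2$ put $m_2=\lfloor n/2\rfloor$ and $m_3=\lfloor2n/3\rfloor$. Cusp forms of weight $2n$ are the sections, on the generic fiber, of
\[\s{S}_n=\Omega^n\bigl((n-1)(c_\infty+c_0)+m_2D_2+m_3D_3\bigr).\]
We also put $\s{S}_1=\Omega$. The fibers away from $\nu$ are integral, so the $q$-expansion principle gives
\begin{equation}\label{qexp}
\H^0(Y,\s{S}_n)[\tfrac1\nu]=\S_{2n}(\Gamma_0(\nu);\Z[\tfrac1\nu]).
\end{equation}
For $n\ge2$ we have $m_2+m_3\ge n$, so $\deg\s{S}_n\ge2ns-2$. For $n\in\{2,3,4\}$ equality holds, and we define
\[\s{L}_n=\s{S}_n\bigl(-ns\,c_\infty-(n-1)s\,c_0\bigr).\]

\begin{lemma}\label{LemAcyclic}
For $n\in\{2,3,4\}$ the bundle $\s{L}_n$ has no cohomology on the fiber at $\nu$, and $\H^1(Y,\s{L}_n)$ has order $t_{2n}$. Moreover $t_6=t_8$.
\end{lemma}

\begin{proof}
The bundle $\s{S}_n$ has degree $ns-1$ on each line. So $\s{L}_n$ has degree $-1$ on $C_\infty$ and degree $s-1$ on $C_0$. A section on the fiber at $\nu$ vanishes on $C_\infty$, hence at $s$ points of $C_0$, hence everywhere. The Euler characteristic is zero, which proves the first claim. Thus $\H^0(Y,\s{L}_n)=0$, and $\H^1(Y,\s{L}_n)$ is finite of order prime to $\nu$.

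Let $\s{S}'=\s{S}_n((n-1)C_0)$. By Lemma \ref{LemUnits}, $\s{L}_n\simeq\s{S}'(-d_{2n}c_\infty)$. The group $\H^1(Y,\s{S}')$ is a quotient of $\H^1(Y,\s{L}_n)$, and it vanishes away from $\nu$ for degree reasons. So it is zero, and there is an exact sequence
\[0\to\H^0(Y,\s{S}')\to\Z^{d_{2n}}\to\H^1(Y,\s{L}_n)\to0.\]
The first map is the restriction of \eqref{coeffs} to a sublattice, whose index is a power of $\nu$ by \eqref{qexp}. Since the cokernel has order prime to $\nu$, this index is $1$.

Finally, $\s{L}_3\otimes w^*\s{L}_4=\Omega^7(-\dv\alpha)\simeq\Omega$. By Grothendieck--Serre duality, $\H^1(Y,\s{L}_3)$ and $\H^1(Y,\s{L}_4)$ have the same order.
\end{proof}

\subsection{Mumford's isomorphism on a pair of lines}\label{S2-Mumford}

Write $\lambda(\s{L})=\det\mathrm{R}\Gamma(\s{L})$ for the determinant of cohomology. It commutes with base change and is multiplicative in exact sequences. We ignore signs. If $\s{L}$ has no cohomology, then $\lambda(\s{L})$ is canonically trivial. We call the image of an element under this trivialization its {\it value}. By Lemma \ref{LemAcyclic}, a generator of the $\Z$-module $\lambda(\s{L}_n)$ has value $\pm t_{2n}$, and this can be computed modulo $\nu$ on the fiber at $\nu$.

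Let $\delta$ be the line bundle of the boundary divisor on the stack of stable curves. Its fiber at a curve is the tensor product, over the nodes, of the tangent lines to the two branches. Suppose that a family has local equations $\xi_i\xi_i'=\tau_i$ at the nodes of a fiber. Then the canonical section of $\delta$ is $\prod\tau_i$ times a generator that restricts to $\bigotimes_i\partial_{\xi_i}\otimes\partial_{\xi_i'}$.

\begin{theorem}[Mumford {\cite[Theorem 5.10]{Mumford}}; see also \cite{Deligne,MB}]\label{ThmMumford}
Let $g\ge2$ and $n\ge2$. On the stack of stable curves of genus $g$ over $\Z$ there is an isomorphism
\[\lambda(\Omega)^{6n^2-6n+1}\otimes\delta^{-n(n-1)/2}\xrightarrow{\ \sim\ }\lambda(\Omega^n).\]
\end{theorem}

We fix one such isomorphism for each $n$. Consider the curve obtained from an $x$-line and a $y$-line by gluing $x_i$ to $y_i$ for $1\le i\le s$. Put $J_x=\prod(x-x_i)$ and $V_x=\prod_{i<i'}(x_i-x_{i'})$, and likewise for $y$. We use the following generators.
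\begin{itemize}
\item $\omega\in\lambda(\Omega)$ is the wedge product of the $s-1$ differentials that have, on the $x$-line, residue $1$ at one $x_i$ with $i<s$, residue $-1$ at $x_s$, and no other poles.
\item $\partial=\bigotimes_i\partial_x\otimes\partial_y$ generates $\delta$.
\item Let $E$ be a divisor away from the nodes, with multiplicities $e_z$ at the finite points $z$ of the $x$-line. Suppose that $\Omega^n(E)$ has degree $N\ge-1$ on that line. Its sections there have the basis
\begin{equation}\label{basis}
x^i\prod_z(x-z)^{-e_z}\,(dx/J_x)^n\qquad(0\le i\le N).
\end{equation}
Suppose the same for the $y$-line, and trivialize $\Omega^n$ at the nodes by residues. Through the normalization sequence, the two bases define a generator $\mu(E)$ of $\lambda(\Omega^n(E))$.
\end{itemize}

\begin{lemma}\label{LemBoundary}
Mumford's isomorphism sends $\omega^{6n^2-6n+1}\otimes\partial^{-n(n-1)/2}$ to $\pm(V_xV_y)^{n^2}\mu(0)$.
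\end{lemma}

\begin{proof}
Work over $\Z[x_1,\ldots,x_s,y_1,\ldots,y_s][1/V_xV_y]$. The image is $u\,\mu(0)$ for a unit $u$ of this ring. Up to sign, $u$ is a monomial in the differences $x_i-x_{i'}$ and $y_i-y_{i'}$. Renumbering the nodes changes $\omega$, $\partial$ and $\mu(0)$ only by signs, so $u=\pm V_x^rV_y^{r'}$ for some integers $r,r'$.

Now multiply the coordinate $x$ by a scalar $c$. This fixes $\omega$ and multiplies $\partial$ by $c^{-s}$. With $N=n(s-2)$, it multiplies $\mu(0)$ by $c$ to the power
\[\tfrac12N(N+1)+n(1-s)(N+1)=-\tfrac12ns(N+1).\]
Hence $u$ is homogeneous in the $x_i$ of degree $\frac12sn(n-1)+\frac12ns(N+1)=n^2\binom s2$. So $r=n^2$, and in the same way $r'=n^2$.
\end{proof}

\subsection{Reduction of the determinants}

\begin{proposition}\label{PropReduction}
Modulo $\nu$ we have
\begin{align*}
t_4&\doteq t_2^{13}\,V^{-4}\,J_2^{-1}J_3^{-3}\,2^{-20}\,3^{-13/2},\\
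t_6&\doteq t_2^{37}\,V^{-12}\,J_2^{-3}J_3^{-8}\,2^{-56}\,3^{-19},\\
t_8&\doteq t_2^{73}\,V^{-24}\,J_2^{-6}J_3^{-16}\,2^{-110}\,3^{-37}.
\end{align*}
\end{proposition}

\begin{proof}
Write $\s{L}_n=\Omega^n(E)$. We build a generator of $\lambda(\s{L}_n)$ over $\Z$ and compute its value on the geometric fiber at $\nu$. That fiber is a pair of lines as above, with $J_x=J(x)$, $J_y=J(y)$ and $V_x,V_y=\pm V$.

{\it Step 1: the generator of $\lambda(\Omega^n)$.}
Restriction to $C_\infty$ identifies the sections of $\Omega$ on the fiber with the span of the $x^idx/J(x)$ for $0\le i\le s-2$. Since $x=q^{-1}+\cdots$, the first $s-1$ coefficients of these differentials form a triangular matrix of determinant $\pm1$. So \eqref{coeffs} has determinant prime to $\nu$ on $\H^0(Y,\Omega)$. By \eqref{qexp} this lattice is then all of $\S_2(\Gamma_0(\nu);\Z)$, and $\nu\nmid t_2$.

A generator of $\lambda(\Omega)$ therefore reduces to $\pm t_2\bigwedge_ix^idx/J(x)$. The residues of these differentials at $x_1,\ldots,x_{s-1}$ have determinant $\pm V^{-1}$, so the reduction is $\pm t_2V^{-1}\omega$.

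By Lemma \ref{LemUnits}, the canonical section of $\delta$ is $\nu^s$ times a generator over $\Z$. This generator reduces to
\[\bigotimes_{\text{nodes}}\partial_v\otimes\partial_{w^*v}=\prod_i\bigl(J'(x_i)J'(y_i)\bigr)^{-1}\partial=V^{-4}\partial.\]
By Lemma \ref{LemBoundary}, a generator of $\lambda(\Omega^n)$ reduces to
\begin{equation}\label{step1}
\pm(t_2/V)^{6n^2-6n+1}\,V^{2n(n-1)+2n^2}\mu(0).
\end{equation}

{\it Step 2: generators along $E$.}
Add the components of $E$ one at a time. They are disjoint by Lemma \ref{LemElliptic}. So $\lambda(\s{L}_n)$ is the tensor product of $\lambda(\Omega^n)$, the lines
\[\det\H^0\bigl(D_e,\Omega^n(iD_e)\bigr)\qquad(e=2,3,\quad1\le i\le m_e),\]
and powers of the cotangent lines at the cusps. The last are generated over $\Z$ by $dq$ and $w^*dq$.

At a finite point $z$ of $C_\infty$, call $(x-z)^{-i}dx^n$ the {\it standard} generator of $\Omega^n(iz)$, and do the same on $C_0$. Write $\N_e$ for the norm of line bundles from $D_e$ to $\Z$. Then
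\[\det\H^0\bigl(D_e,\Omega^n(iD_e)\bigr)=\N_e(\Omega)^{n-i}\otimes\N_e(\Omega(D_e))^i\otimes\det\s{O}_{D_e}.\]
We compare generators over $\Z$ of the three factors with the standard ones at the two points of $D_e$ above $\nu$. For $\det\s{O}_{D_e}$ the ratio is $\pm\f{d}_e^{1/2}$. By adjunction, residues identify $\Omega(D_e)|_{D_e}$ with the inverse different of $D_e$, so for $\N_e(\Omega(D_e))$ the ratio is $\pm\f{d}_e^{-1}$. Let $\beta_e$ be the ratio for $\N_e(\Omega)$.

By Lemma \ref{LemUnits}, $\alpha$ generates $\Omega^3\otimes\Omega(D_2)^3$ along all of $D_2$, and $\Omega^2\otimes\Omega(D_3)^4$ along all of $D_3$. On $C_\infty$ it equals
\[\frac{dx^6}{J(x)^6x^4(x-1728)^3},\]
and it has the same form on $C_0$. Taking norms of leading coefficients gives
\[\beta_2^3\,\f{d}_2^{-3}=\pm1728^{-8}J_2^{-12},\qquad\beta_3^2\,\f{d}_3^{-4}=\pm1728^{-6}J_3^{-12}.\]
Thus $\beta_2\doteq2^{-12}3^{-8}J_2^{-4}$ and $\beta_3\doteq2^{-18}3^{-3}J_3^{-6}$. Taking the product over $i$ and $e$, the integral generators along $E$ reduce to
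\begin{equation}\label{step2}
\pm\prod_{e=2,3}\beta_e^{\,nm_e-m_e(m_e+1)/2}\;\f{d}_e^{-m_e^2/2}
\end{equation}
times the standard ones.

{\it Step 3: from $\mu(0)$ to $\mu(E)$.}
Suppose that a finite point $z$ of $C_\infty$ is added to a divisor $E'$ with multiplicities $e_{z'}$. The basis \eqref{basis} for $E'$, together with
\[(x-z)^{-1}\prod_{z'}(x-z')^{-e_{z'}}(dx/J(x))^n,\]
differs from the basis for $E'+z$ by a matrix of determinant $\pm1$. Reading off the leading coefficient of the new vector at $z$, we see that $\mu(E')$ tensored with the standard generator at $z$ is
\[\pm J(z)^n\prod_{z'\ne z}(z-z')^{e_{z'}}\;\mu(E'+z).\]
We add the elliptic points first and remove the cusps afterwards, so all degrees stay at least $-1$. Removing a cusp deletes the last vector of \eqref{basis}, whose leading coefficient in $q$ is $\pm1$. Counting both lines, $\mu(0)$ tensored with all the standard generators is
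\begin{equation}\label{step3}
\pm\bigl(J_2^{nm_2}J_3^{nm_3}1728^{m_2m_3}\bigr)^2\mu(E).
\end{equation}

{\it Step 4: the value of $\mu(E)$.}
The basis on $C_\infty$ is empty and the basis on $C_0$ has $s$ elements. The value of $\mu(E)$ is the determinant of their evaluations at the nodes:
\begin{equation}\label{step4}
\det\Bigl(y_l^{\,i}\,(y_l-1728)^{-m_2}y_l^{-m_3}J'(y_l)^{-n}\Bigr)_{i,l}=\pm V^{1-2n}J_2^{-m_2}J_3^{-m_3}.
\end{equation}

Multiplying the factors in \eqref{step1}--\eqref{step4}, we obtain
\begin{multline*}
t_{2n}\doteq t_2^{6n^2-6n+1}V^{-2n(n-1)}\,1728^{2m_2m_3}\\
\times\prod_{e=2,3}J_e^{(2n-1)m_e}\beta_e^{\,nm_e-m_e(m_e+1)/2}\,\f{d}_e^{-m_e^2/2}.
\end{multline*}
The proposition is the three cases $(n,m_2,m_3)=(2,1,1),(3,1,2),(4,2,2)$.
\end{proof}

\subsection{The supersingular polynomial}

\begin{lemma}\label{LemMerel}
We have $J_3\doteq2a$ and $V^{12}J_2^3J_3^4\doteq\s{M}^4$.
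\end{lemma}

\begin{proof}
Note that $c^s\doteq1$ for every $c\in\F_\nu^\times$. The Hasse invariant is the modular form $\Delta^sJ(j)$. Its value on $y^2=x^3+1$ is the trace of Frobenius, which is $\pm2a$. This gives the first claim.

Let $m=6s$, and let $H(X)=\sum_i\binom mi^2X^i\in\F_\nu[X]$. This is the monic polynomial whose roots are the supersingular Legendre parameters. So
\[H(X)=256^{-s}\bigl(X(X-1)\bigr)^{2s}J(\phi(X)),\qquad\phi(X)=\frac{256(X^2-X+1)^3}{X^2(X-1)^2}.\]
Comparing divisors and leading terms gives $4X^4(X-1)^4(\phi')^6=\phi^4(\phi-1728)^3$. The product of $X(X-1)$ over a fiber of $\phi$ is $1$. So the product of $\phi'$ over the fiber above $j$ is $\pm\frac14j^4(j-1728)^3$. Taking the product of $H'$ over the roots of $H$, we find
\[\disc H\doteq V^{12}J_2^3J_3^4.\]

This discriminant is evaluated in \cite{Lec}, and the evaluation is short. Since $m\equiv-m-1\bmod\nu$, we have $H=\sum_i(-1)^i\binom mi\binom{m+i}iX^i$. This is the Legendre polynomial of degree $m$ for the interval $[0,1]$. By the formula of Stieltjes and Hilbert \cite[Theorem 6.71]{Szego}, its monic multiple has discriminant
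\[\prod_{i=1}^mi^{3i-2}(m+i)^{-(m+i-2)}.\]
With $l=m+1-i$ we have $(m+i)^{m+i-2}\equiv\pm l^{-l-1}\bmod\nu$. Hence $\disc H=\pm\s{M}^4/m!$. Finally $(m!)^2\equiv-1\bmod\nu$ by Wilson's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLaw}]
The first two claims were proved in Lemma \ref{LemAcyclic} and in Step 1 above. Since $t_6=t_8$, Proposition \ref{PropReduction} gives
\[t_2^{36}\doteq24^{18}V^{12}J_2^3J_3^8.\]
Raise the first two formulas of that proposition to the power $36$ and substitute. The results are
\[t_4^{36}\doteq2^{-18}V^{12}J_2^3J_3^{-4},\qquad t_6^{36}\doteq6^{-18}V^{12}J_2^3J_3^8.\]
Now apply Lemma \ref{LemMerel}.
\end{proof}

\section{Merel's number and power residues}\label{S3}

This section proves the following.

\begin{proposition}\label{PropPrimes}
Let $M$ be a positive multiple of $2^7\cdot3$. A set of primes $\nu\equiv1\bmod M$ of positive lower density has both of these properties: every prime factor of $M$ is an eighth power modulo $\nu$, and $\s{M}$ is not a fourth power modulo $\nu$.
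\end{proposition}

We first reduce to a question on power residues of Frobenius traces, of the kind raised by Weston and Zaurova \cite{WZ}. We then use the spin method of Friedlander and Iwaniec \cite{FI} and of Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR}. Koymans \cite{Koymans} treats similar symbols over $\Q(\zeta_8)$, and Koymans and Uttenthal \cite{KU} apply the method to cubic residues of traces.

\subsection{Reduction to a spin symbol}

\begin{lemma}\label{LemFactorials}
Suppose that $\nu\equiv1\bmod32$ and that $2$ is an eighth power modulo $\nu$. Write $\nu=A^2+B^2$ with $A$ odd. Then $\s{M}$ is a fourth power modulo $\nu$ if and only if $2A$ is an eighth power.
\end{lemma}

\begin{proof}
Let $\log:\F_\nu^\times\to\Z/8\Z$ be a surjective homomorphism. It kills $2$ and $\sqrt{-1}$. Put $h=(\nu-1)/8$ and $G_r=\log\,(rh)!$. Wilson's theorem gives $G_{8-r}=-G_r$ and $G_4=0$.

For $r\in\{1,2,3\}$ we have $4l+r\equiv-4(2rh-l)\bmod\nu$. So the sum of $\log i$ over $i\le4h$ with $i\equiv r\bmod4$ is $G_{2r}-G_{2r-1}$. Splitting the even $i\le4h$ according to their class modulo $4$ gives $G_2=G_1-G_3$. Therefore
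\[\log\s{M}\equiv(G_2-G_1)-2G_3+3(G_3-G_2)=-3G_2\equiv G_2\pmod4.\]
Gauss's congruence $\binom{4h}{2h}\equiv\pm2A\bmod\nu$ gives $\log2A=-2G_2$, and the lemma follows.
\end{proof}

Let $\s{O}=\Z[\zeta_8]$, a principal ideal domain, and let $\sigma_r$ be its automorphism $\zeta_8\mapsto\zeta_8^r$. Write $(\frac{\cdot}{\cdot})$ for the eighth power residue symbol, and $(\frac{\cdot}{\cdot})_{2,F}$ for the quadratic symbol of a field $F$.

An element $\xi\equiv1\bmod2^6$ of $\s{O}$ is an eighth power in the completion at $2$. So the power reciprocity law reads $(\frac\gamma\xi)=(\frac\xi{\f{g}})$, where $\f{g}$ is the odd part of the ideal $(\gamma)$. In particular $(\frac\gamma\xi)=1$ when $\gamma$ is $2$ or a unit.

For an ideal $\f{n}$ of $\s{O}$ with a generator $\xi\equiv1\bmod M$, define
\[\kappa(\f{n})=\Bigl(\frac{\sigma_3\xi}{\xi}\Bigr).\]
This is independent of $\xi$, by the last remark. Put $\kappa(\f{n})=0$ for all other ideals.

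\begin{lemma}\label{LemSpin}
Let $\xi\equiv1\bmod M$.
\begin{itemize}
\item[a.] We have $\xi=x+y\sqrt{-1}$ with $x,y\in\Z[\sqrt{-2}]$, and $\kappa((\xi))=(\frac yx)_{2,\Q(\sqrt{-2})}$.
\item[b.] Suppose that $\xi$ has prime norm $\nu$. Then $\nu\equiv1\bmod M$, and the prime factors of $M$ are eighth powers modulo $\nu$. Moreover $\kappa((\xi))$ is $1$ if $\s{M}$ is a fourth power modulo $\nu$, and $-1$ otherwise.
\end{itemize}
\end{lemma}

\begin{proof}
Let $r\in\{3,7\}$, and let $F$ be the fixed field of $\sigma_r$. Then $\xi=x+y\sqrt{-1}$ with $x,y$ integers of $F$, where $x=(\xi+\sigma_r\xi)/2\equiv1\bmod2^6$. By reciprocity,
\[\Bigl(\frac{\sigma_r\xi}\xi\Bigr)=\Bigl(\frac{2x}\xi\Bigr)=\Bigl(\frac\xi x\Bigr)=\Bigl(\frac yx\Bigr).\]

Let $\f{q}\nmid2y$ be a prime of $F$, of norm $Q$. If $\f{q}$ splits as $\f{Q}\cdot\sigma_r\f{Q}$, then $(\frac y{\f{q}\s{O}})=(\frac y{\f{Q}})^{1+r}$. If $\f{q}$ is inert, then $Q\equiv r\bmod8$ and $(\frac y{\f{q}\s{O}})\equiv y^{(Q-1)(Q+1)/8}\bmod\f{q}$. In both cases the symbol is $(\frac y{\f{q}})_{2,F}$ for $r=3$, and it is $1$ for $r=7$. This proves (a.). It also shows that $(\frac{\sigma_7\xi}\xi)=1$ whenever this symbol is nonzero.

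In (b.), the congruence for $\nu$ is clear and the claim about the factors of $M$ is reciprocity. Write $\xi\cdot\sigma_5\xi=A+B\sqrt{-1}$, so that $A$ is odd and $\nu=A^2+B^2$. Then $2A\equiv\sigma_3\xi\cdot\sigma_7\xi\bmod\xi$. The four conjugates of $\xi$ are coprime, so $(\frac{2A}\xi)=\kappa((\xi))=\pm1$. Now apply Lemma \ref{LemFactorials}.
\end{proof}

\subsection{Linear and bilinear sums}

We use Vinogradov's sieve in the following form.

\begin{theorem}[{\cite[Proposition 5.2]{FIMR}}]\label{ThmSieve}
Let $\kappa$ be a function on the nonzero ideals of a number field, with $|\kappa|\le1$. Suppose that for some $\theta>0$ and all $\epsilon>0$,
\begin{itemize}
\item[i.] $\displaystyle\sum_{\N\f{n}\le X,\ \f{a}\mid\f{n}}\kappa(\f{n})\ll X^{1-\theta}$, uniformly in the ideal $\f{a}$; and
\item[ii.] $\displaystyle\sum_{\N\f{m}\le X}\sum_{\N\f{n}\le Y}a_{\f{m}}b_{\f{n}}\kappa(\f{m}\f{n})\ll_\epsilon(XY)^{1+\epsilon}\min(X,Y)^{-\theta}$ whenever $|a_{\f{m}}|,|b_{\f{n}}|\le1$.
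\end{itemize}
Then $\sum_{\N\f{p}\le X}\kappa(\f{p})\ll X^{1-\theta'}$ for some $\theta'>0$, where $\f{p}$ runs over prime ideals.
\end{theorem}

Both hypotheses will follow from one standard estimate. Let $F$ be $\Q(\sqrt{-2})$ or $\Q(\zeta_8)$, of degree $n$, and fix a constant $C$. Let $\s{B}(X)$ be the set of nonzero integers of $F$ whose coordinates in a fixed integral basis are at most $CX^{1/n}$ in absolute value.

\begin{lemma}\label{LemBilinear}
If $X\ge Y\ge1$ and $|a_x|,|b_y|\le1$, then
\[W=\sum_{x\in\s{B}(X)}\ \sum_{y\in\s{B}(Y)\text{ odd}}a_xb_y\Bigl(\frac xy\Bigr)_{2,F}\ll_{C,\epsilon}X^{1+\epsilon}Y^{15/16}.\]
\end{lemma}

\begin{proof}
First suppose that $X\ge Y^4$. By Cauchy's inequality,
\[|W|^2\ll X\sum_{y,y'}\Bigl|\sum_{x\in\s{B}(X)}\Bigl(\frac x{yy'}\Bigr)_{2,F}\Bigr|.\]
There are $\mathrm{O}(Y^{1+\epsilon})$ pairs for which $(yy')$ is the square of an ideal. For the other pairs, the character sums to zero over a fundamental parallelepiped of the lattice $(yy')$, and we may take this to have diameter $\mathrm{O}(Y^{2/n})$. So the inner sum is $\ll X^{1-1/n}Y^{2/n}\le XY^{-1/2}$. Hence $W\ll XY^{3/4}$.

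In general, H\"older's inequality gives $|W|^4\ll Y^3\sum_y|\sum_xa_x(\frac xy)_{2,F}|^4$. Expanding the fourth power turns the last double sum into a sum of the original shape. It has $X^4$ in place of $X$, a larger constant $C$, and coefficients $\mathrm{O}(X^\epsilon)$. The first case gives $|W|^4\ll X^{4+\epsilon}Y^{15/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropPrimes}]
We check the hypotheses of Theorem \ref{ThmSieve} for our $\kappa$. Implied constants may depend on $M$.

For (ii.), assume by symmetry that $X\ge Y$. Fix the ray class of $\f{m}$ modulo $M$. Only ideals $\f{n}$ in the inverse class contribute. Choose generators $\xi\in\s{B}(X)$ of $\f{m}$ and $\xi'\in\s{B}(Y)$ of $\f{n}$ in fixed, mutually inverse residue classes modulo $M$. Then
\[\kappa(\f{m}\f{n})=\Bigl(\frac{\sigma_3\xi}\xi\Bigr)\Bigl(\frac{\sigma_3\xi'}{\xi'}\Bigr)\Bigl(\frac{\sigma_3\xi}{\xi'}\Bigr)\Bigl(\frac{\xi'}{\sigma_3\xi}\Bigr)^3.\]
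By reciprocity, the product of the last two factors is a constant times $(\frac{\sigma_3\xi}{\xi'})^4$. This is the quadratic symbol of $\Q(\zeta_8)$, so Lemma \ref{LemBilinear} gives (ii.) for any $\theta\le1/16$.

For (i.), put $T=X^{1/300}$. If $\N\f{a}>T$, the trivial bound $\mathrm{O}(X/T)$ suffices. Otherwise, choose the generators $\xi=x+y\sqrt{-1}$ in a fundamental cone for the units congruent to $1$ modulo $M$. They then range over a dilate $X^{1/4}\s{R}$ of a fixed bounded region with Lipschitz boundary.

Cover this dilate by $\mathrm{O}(T^4)$ cubes of side $X^{1/4}/T$, each the product of a square for $x$ and a square for $y$. The cubes that meet the boundary contribute $\mathrm{O}(X/T)$, and so do the terms with $y=0$. In each remaining cube, split $x$ and $y$ into classes modulo $M\N\f{a}$. This makes $\mathrm{O}(T^4)$ sums per cube, in which the conditions on $x$ and $y$ are independent. By Lemmas \ref{LemSpin}.a and \ref{LemBilinear}, each of these sums is $\ll X^{1-1/32+\epsilon}$. The total is $\ll X/T+T^8X^{1-1/32+\epsilon}\ll X^{1-1/300}$.

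So Theorem \ref{ThmSieve} applies. The principal ray class modulo $M$ contains $\gg X/\log X$ primes of degree one and norm at most $X$. Asymptotically half of them therefore have $\kappa=-1$. Their norms are the required primes, by Lemma \ref{LemSpin}.b.
\end{proof}

\section{Products of the reciprocity law}\label{S4}

\subsection{Galois representations with large image}

\begin{proposition}\label{PropImage}
Let $p\ge5$ be a prime dividing $t_4$. There is an eigenform $f\in\S_1(16\nu,\varepsilon;\Fbar{p})$ satisfying (a.) and (b.) of Theorem \ref{ThmFields}.
\end{proposition}

\begin{proof}
We have $p\ne\nu$ by Theorem \ref{ThmLaw}. Choose $F\in\S_4(\Gamma_0(\nu);\Z)$ that is nonzero modulo $p$ and whose first $3s$ coefficients are divisible by $p$. The form $\eta(4z)^6$ has weight $3$, level $16$ and character $\varepsilon$. Its fourth power is $\Delta(4z)$, so modulo $p$ it vanishes only at cusps. Modulo $p$, the form $F^4/\Delta(\nu z)$ vanishes at both cusps of $X_0(\nu)$. Hence
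\[f_0=F(4z)/\eta(4\nu z)^6\bmod p\]
is a nonzero element of $\S_1(16\nu,\varepsilon;\F_p)$. Choose a system of eigenvalues for the $T_\ell$ with $\ell\nmid2p\nu$ that occurs in the Hecke module generated by $f_0$. Let $f$ be an eigenform with these eigenvalues.

We claim that $\rho_f$ is irreducible. The bundle $\s{S}_{(p+3)/2}(-3s\,c_\infty)$ has degree at least $5s-2$, which exceeds $\deg\Omega=2s-4$. So $FE_{p-1}$ is congruent modulo $p$ to a $p$-integral cusp form $G$ of weight $p+3$ for $\Gamma_0(\nu)$ whose first $3s$ coefficients are zero. Then $g=G/\eta(\nu z)^6$ is a cusp form of weight $p$ in characteristic zero, and $g(4z)$ has the same $q$-expansion as $f_0$ modulo $p$. By the Deligne--Serre lifting lemma, $\rho_f$ is the reduction of the Galois representation of some cuspidal automorphic representation $\pi$ onto which $g(4z)$ projects nontrivially.

Since $v^3=\eta(z)^6/\eta(\nu z)^6$ is invariant under $\Gamma_0(\nu)$, the form $g$ transforms under $\Gamma_0(\nu)$ by the character of $\eta^{-6}$. This character factors through $\SL_2(\Z/4\Z)$. It takes the value $-1$ on $u=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and on all conjugates of $u$ under $\GL_2(\Z/4\Z)$. A translate of the adelic form of $g(4z)$ corresponds to $g$ and is invariant under the matrices $\mathrm{diag}(c,1)$ with $c\in\hat{\Z}^\times$. By strong approximation, every $\GL_2(\Z_2)$-conjugate of $u$ acts on this translate by $-1$. So $\pi_2$ has a nonzero vector with the same property.

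Such a vector $\varphi$ cannot lie in a representation induced from the Borel subgroup. It would satisfy $\varphi(\gamma)=\varphi(u\gamma)=-\varphi(\gamma)$ for all $\gamma\in\GL_2(\Z_2)$, and so it would vanish. Hence $\pi_2$ is supercuspidal.

By local--global compatibility \cite{Carayol}, the Galois representation of $\pi$ is irreducible on a decomposition group at $2$. The projective image of that group is $\mathrm{A}_4$, $\mathrm{S}_4$, or a dihedral group whose cyclic part is a quotient of $L^\times/\Q_2^\times$ for a quadratic extension $L/\Q_2$. In each case its order is divisible only by $2$ and $3$. So the representation stays irreducible modulo $p$, which proves the claim.

The representation $\rho_f$ is unramified at $p$, its conductor divides $16\nu$, and inertia at $\nu$ acts unipotently. For $p\ge5$, an irreducible modular representation that is unramified at $p$ arises from a Katz cusp form of weight $1$ whose level is its conductor \cite{Diamond,Edi92,CV}. There are no nonzero Katz cusp forms of weight $1$ and level less than $23$ \cite[Section 1]{Buz}. So $\rho_f$ is ramified at $\nu$, and the image of inertia there has order $p$. By Dickson's classification, an irreducible finite subgroup of $\PGL_2(\Fbar{p})$ of order divisible by $p\ge5$ is conjugate to $\PSL_2(\F_q)$ or $\PGL_2(\F_q)$.
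\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmFields}]
Apply Proposition \ref{PropPrimes} with $M=2^7\cdot3\cdot\prod_{\ell\in\Sigma}\ell$, and let $\nu=a^2+3b^2$ be one of the primes it provides.

By quadratic reciprocity every odd prime factor of $b$ is a square modulo $\nu$. So is $2$, and hence so is $b$. Since $(a/b)^2\equiv-3$ is a fourth power, $a$ is a square too. Thus $(2a)^8$ and $2^{18}$ are sixteenth powers modulo $\nu$. The twelfth roots of unity are also sixteenth powers, because $\nu\equiv1\bmod64$.

By Theorem \ref{ThmLaw}, $t_4^{36}/\s{M}^4$ is a sixteenth power, so $t_4/\s{M}$ is a fourth power. Therefore $t_4$ is not a fourth power modulo $\nu$, and it has a prime factor $p$ that is not one either. This $p$ does not divide $M$, so $p\ge5$ and $p\notin\Sigma$. Proposition \ref{PropImage} completes the proof.
\end{proof}

\begin{remark}
The argument does not say which prime $p$ occurs. It leaves open whether every characteristic has a weight $1$ eigenform with large image.
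\end{remark}

\subsection{Growth of torsion}

\begin{proof}[Proof of Theorem \ref{ThmGrowth}]
Merel's number cancels in the quotient of the first two congruences of Theorem \ref{ThmLaw}. So $\nu$ divides
\[t_2^{432}-48^{216}(2a)^{144}t_4^{432}.\]
This integer is nonzero, because the $3$-adic valuations of its two terms differ modulo $144$. If $\nu\le X$ is an exception, then $t_2t_4\le X^{1/2-\epsilon}$ and $a\le X^{1/2}$. There are $\mathrm{O}(X^{1-\epsilon}\log X)$ such triples $(t_2,t_4,a)$. For each of them the displayed integer has $\mathrm{O}(\log X)$ prime factors.
\end{proof}

\subsection{The Eisenstein ideal, and an example}

Let $r\ge5$ be a prime dividing $\nu-1$. Mazur \cite{Mazur} asked for the $\Z_r$-rank of the weight $2$ Hecke algebra of level $\nu$, completed at the Eisenstein prime above $r$. Merel \cite[Th\'eor\`eme 2]{Merel} proved that the rank exceeds $1$ exactly when $\s{M}$ is an $r$th power modulo $\nu$. Theorem \ref{ThmLaw} turns this into a statement about weight $1$ torsion:

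\begin{proposition}
The rank exceeds $1$ if and only if $t_2^{18}\,24^{-9}(2a)^{-2}$ is an $r$th power modulo $\nu$.
\end{proposition}

\begin{example}
Let $\nu=61=7^2+3\cdot2^2$. The weight $2$ newforms are $q-q^2-2q^3-q^4+\cdots$ and the conjugates of
\[q+\gamma q^2+(3-\gamma^2)q^3+(\gamma^2-2)q^4+\cdots,\qquad\gamma^3-\gamma^2-3\gamma+1=0.\]
In $\Z\times\Z[\gamma]$ the Hecke algebra has index $2$, and the span of $T_1,\ldots,T_4$ has index $4$. So $t_2=2$.

The relation $\doteq$ on $\F_{61}^\times$ is equality of discrete logarithms modulo $5$. To base $2$, the logarithms of $t_2$, $24$, $2a=14$ and $\s{M}$ are $1$, $4$, $0$ and $1$ modulo $5$. The first congruence of Theorem \ref{ThmLaw} reads $36\equiv18\cdot4+4\cdot0+4\cdot1\bmod5$, which is correct.
\end{example}

\end{document}
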